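\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Br}{\operatorname{Bar}}
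\newcommand{\nuc}{\operatorname{nuc}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Proof}{{\sl Proof.}\quad}
\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}

\title[Noncommutative K3 surfaces and their periods]{Analytic noncommutative K3 surfaces and surjectivity of the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hochschild cochains control the deformations of an associative algebra \cite{Ger}. For a category there is a complication. A Hochschild class may create curvature, and a curved $A_\infty$-category has no evident derived category \cite{KL}. This curvature problem has been studied over Artin rings and formal power series rings in \cite{LV,BKP,LL}. Iwanari \cite{Iw} solved it over Artin rings in the presence of a complete $t$-structure: every point of the Hochschild formal moduli problem is then an actual stable $\infty$-category. In all these works the parameter is nilpotent or formal. A moduli space of categories requires more, since one must be able to give the parameter a numerical value.

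K3 surfaces are the basic test. Let $\Lambda=U^{4}\oplus E_8(-1)^{2}$ be the Mukai lattice, and put
\[
\QQQ=\{[\Omega]\in\mathbb{P}(\Lambda_\CC)\mid (\Omega,\Omega)=0,\ (\Omega,\overline{\Omega})>0\}.
\]
Both $\QQQ$ and the group $\HH^2$ of a K3 surface have dimension $22$. Huybrechts \cite{Huy} proved that every point of $\QQQ$ is the period of a generalized Calabi--Yau structure. Such a structure is expected to have a category of branes, which should be a noncommutative K3 surface (see \cite{Kap}). K3 surfaces provide $20$-dimensional families of categories. Twisted K3 surfaces provide $21$-dimensional families, and so does a construction of Markman--Mehrotra \cite{MM}, which is conditional on a conjecture about hyperholomorphic sheaves. In each of these families some nonzero integral class stays of Hodge type, so their periods lie on countably many hypersurfaces. Beyond these hypersurfaces we know only of infinitesimal and formal constructions \cite{Tod,Kon,Iw}. For complex tori, by contrast, explicit non-formal models exist \cite{Blo}.

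In this paper we construct a noncommutative K3 surface for every point of $\QQQ$. We use curved $A_\infty$-categories $A$ with Banach morphism spaces, whose operations $m_k$ grow at most geometrically in $k$. We write $\Tw(A)$ for the uncurved $A_\infty$-category of twisted complexes over $A$ with Banach multiplicity spaces. The main result is the following (see Theorems~\ref{family}, \ref{local} and \ref{surj} for precise statements).

\begin{Theorem}\label{intro1}
Let $X$ be a complex projective K3 surface. There are a ball $S\subset\HH^2(X)$ and a holomorphic family $(A_s)_{s\in S}$, with $A_0$ a Dolbeault model of $X$, such that:
\begin{enumerate}
\item Every $A_s$ has Hochschild cohomology of dimensions $1,0,22,0,1$. The category $\Tw(A_s)$ is nonzero, is generated by five objects, and satisfies Serre duality of dimension two.
\item Periodic cyclic cohomology defines a period map $S\to\QQQ$, which is a local isomorphism at $0$.
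\end{enumerate}
Moreover, every point of $\QQQ$ is the period of some $A_s$, for a suitable marked surface $X$.
\end{Theorem}

Convergence of the operations does not by itself produce a single nonzero object of $\Tw(A_s)$. The curvature of $A_s$ is not topologically nilpotent, so one cannot argue order by order, as one does with a $t$-structure. Objects of finite rank are obstructed by their Chern characters. We therefore need the following non-formal solution of the curvature problem (Theorem~\ref{surface}).

\begin{Theorem}\label{intro2}
Every smooth complex projective surface has a Dolbeault model $A$ with the following property. For every sufficiently small convergent curved deformation $A_\gamma$ of $A$, the category $\Tw(A_\gamma)$ is nonzero and is generated by five objects.
\end{Theorem}

The idea is that the obstruction to deforming an object is a trace, while the algebra of operators on a Hilbert space has no trace. Using Cuntz isometries \cite{Cun} we write down complexes of infinite rank with $\Ext^2=0$. They deform in all directions at once. We then reformulate generation as the vanishing of one Hochschild group, and show that this vanishing survives perturbation. To pass from a ball to all of $\QQQ$ we use Ratner's theorem, following the method of Verbitsky \cite{Ver}. Geometric bounds on $A_\infty$-operations were used for moduli of objects in \cite{Fuk,Tu}.

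The scope of the result should be stated clearly. The Hochschild and cyclic invariants are computed from the presentation $A_s$. The lattice is carried over from $X$ by the Gauss--Manin connection, and we do not identify it with a $K$-group of $\Tw(A_s)$. We prove no Torelli theorem and construct no $t$-structure on $\Tw(A_s)$.

The paper is arranged as follows. Section~\ref{Pre} sets up convergent deformations and twisted complexes. Section~\ref{Gen} contains the estimates and the construction of generators. Section~\ref{Main} proves the main results.

\section{Preliminaries}\label{Pre}

{\it Notation and Terminology.}
We work over $\CC$, and $X$ is a smooth connected projective surface.
\begin{itemize}
\item Graded Banach spaces live in finitely many degrees. Maps and homotopies between them are bounded. Finite direct sums carry the sum norm.
\item $\otimes$: the completed projective tensor product, unless it is called algebraic.
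\item $\BB(V,W)$: the space of bounded operators. We put $\BB(V)=\BB(V,V)$ and $V^*=\BB(V,\CC)$.
\item $[-,-]$: the graded commutator. Signs written $\pm$ are given by the Koszul rule.
\end{itemize}

A Banach complex is {\it finite} if it is homotopy equivalent to a finite-dimensional complex. Finite complexes are closed under cones, duals and tensor products. A quasi-isomorphism between them is a homotopy equivalence. Their algebraic and completed tensor products are quasi-isomorphic. We use the homological perturbation lemma \cite{Cra} for perturbations that are small in norm or with respect to a complete filtration.

\subsection{Dolbeault models}
Choose a finite list of line bundles that generates $D^b(X)$ as a thick subcategory. For $a,b$ in the list, let $A(a,b)$ consist of the $(0,*)$-forms $\alpha$ with values in $a^{-1}\otimes b$ such that $\alpha$ and $\bar\partial\alpha$ have Sobolev class $H^3$. With the graph norms this is a Banach dg category $A$, which we call a {\it Dolbeault model} of $X$. The Green operator shows that $A$ is a finite complex.

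We regard $A$ as an algebra over the span $\kk$ of its identity morphisms, and put $\bar A=A/\kk$. Forgetting the topology, $A$ is a smooth dg algebra. Its derived category of bimodules is the quasi-coherent derived category of $X\times X$, and $A$ corresponds to $\OO_\Delta$ \cite{Toe}.

\subsection{Convergent deformations}
For a Banach dg bimodule $M$, let $(C(M),D)$ be the normalized Hochschild complex. A cochain is a sequence $\varphi=(\varphi_k)_{k\ge0}$ of bounded $\kk$-bimodule maps $\bar A[1]^{\otimes_\kk k}\to M$. When $M$ is finite, the filtration by arity shows that $C(M)$ computes the algebraic Hochschild cohomology. Put
\[
\|\varphi\|_\rho=\sum_k\|\varphi_k\|\rho^k .
\]

\begin{Definition}
A {\it deformation of radius $\rho_+$} is a cochain $\gamma\in C^2(A)$ with $\|\gamma\|_{\rho_+}<\infty$ and $D\gamma+\gamma\circ\gamma=0$. Adding $\gamma$ to the operations of $A$ gives a strictly unital curved $A_\infty$-category $A_\gamma=(A,m)$, with curvature $m_0=\gamma_0$.
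\end{Definition}

Suppose that $M$ becomes a unital $A_\gamma$-bimodule when we add maps
\[
\nu_{k,l}:\bar A[1]^{\otimes_\kk k}\otimes_\kk M\otimes_\kk\bar A[1]^{\otimes_\kk l}\to M
\]
to its operations. We put $\|\nu\|_\rho=\sum\|\nu_{k,l}\|\rho^{k+l}$. The Hochschild differential becomes
\[
D_\gamma=D+R_\gamma+L_\nu .
\]
Here $R_\gamma\varphi=\pm\varphi\circ\gamma$ inserts $\gamma$ into each argument of $\varphi$ in turn, and $L_\nu\varphi$ inserts $\varphi$ into the $M$-argument of $\nu$. For $M=A$ and $M=A^*$, the maps $\nu_{k,l}$ are $\gamma_{k+l+1}$ and its transposes.

Given $\rho<\rho_+$, let $\CCC(M)$ be the space of cochains with $\|\varphi\|_{\rho'}<\infty$ for all $\rho'<\rho$. It is a Fr\'echet space in each degree, and $D_\gamma$ is continuous on it if $\|\nu\|_\rho<\infty$. We define
\[
\HH^*(A_\gamma,M)=H^*(\CCC(M),D_\gamma).
\]

\subsection{Twisted complexes}

\begin{Definition}
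An object of $\Tw(A_\gamma)$ is a pair $F=(V_F,\theta_F)$. Here $V_F$ is a graded Banach $\kk$-module, and $\theta_F:V_F\to A\otimes_\kk V_F$ is a $\kk$-linear map of degree one. We require $\|\theta_F\|<\rho$ for some equivalent norm on $V_F$, and
\[
\sum_{k\ge0}m_k(\theta_F,\dots,\theta_F)=0 .
\]
Morphism spaces are $\hom(F,F')=\BB_\kk(V_F,A\otimes_\kk V_{F'})$. To apply $m_k$ to such maps, compose them and apply $m_k$ to the resulting $k$ factors of $A$. The operations of $\Tw(A_\gamma)$ are obtained by inserting the maps $\theta$ in all possible ways.
\end{Definition}

These series converge because $\rho<\rho_+$. The result is an uncurved, strictly unital $A_\infty$-category. The strictly triangular part of a twisting map can be made small by rescaling norms. Hence $\Tw(A_\gamma)$ is closed under shifts, cones, and tensor products with Banach complexes. For the same reason $\Tw(A)$ contains the usual twisted complexes, which give $D^b(X)$ up to direct summands.

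For a deformed bimodule $M$ we have the twisted complexes of Banach spaces
\[
M(F,F')=\BB_\kk(V_F,M\otimes_\kk V_{F'}).
\]
The equation for $\theta_F$ implies that evaluation
\begin{equation}\label{ev}
\CCC(M)\to M(F,F),\qquad \varphi\mapsto\varphi_F=\sum_k\varphi_k(\theta_F,\dots,\theta_F),
\end{equation}
is a chain map.

\begin{Definition}
Objects $E_1,\dots,E_n$ {\it generate} $\Tw(A_\gamma)$ if every object is a homotopy retract of an iterated extension of $E_1\otimes Y_1,\dots,E_n\otimes Y_n$, for some Banach complexes $Y_i$.
\end{Definition}

\section{Tame homotopies and generators}\label{Gen}

\subsection{}
The operator $R_\gamma$ is unbounded, since it has $k$ terms on a cochain of arity $k$. We look for a homotopy whose commutator with $R_\gamma$ is bounded. It will come from the smoothness of $X$.

Let $\epsilon:\Br\to A$ be the normalized bar resolution. Let $\Br_{\le N}$ be its completed part of length at most $N$.

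\begin{Lemma}\label{sigma}
There is a bimodule $P$, the completion of a finite semifree resolution of $A\oplus A[-1]$, with the following property. There are a map of dg bimodules $j:P\to\Br_{\le N}$, a number $\rho_0>0$, and a cocycle $\sigma\in C^0(P)$ such that $\epsilon j\sigma=1$ and $\|\sigma\|_{\rho_0}<\infty$.
\end{Lemma}

\Proof
The bimodule $A\oplus A[-1]$ is perfect and has class zero in $K_0$. By Thomason's description of dense subcategories \cite{Tho}, it has a finite semifree resolution $f:P\to A\oplus A[-1]$. We add contractible free summands with generators mapping to the two units. Then $f$ has a bounded $\kk$-bilinear section as a graded map. By semifreeness, the first component of $f$ lifts through $\epsilon$ to a map $j$. Its image has bounded length.

All these maps are determined by finitely many algebraic tensors, so they extend to the completion of $P$. The completed $f$ is a quasi-isomorphism of finite complexes. Hence its kernel $Y$ has a $\kk$-bilinear contraction $g$.

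Composition with $g$ acts on $C(Y)$. It anticommutes with all terms of $D$ that act on the arguments. Thus $[D,g]=1+K$, where $K$ comes from the left and right actions on $Y$. The operator $K$ commutes with $D$, raises arity by one, and has norm bounded independently of the arity.

Lift $(1,0)$ to a cochain $\sigma^0\in C^0(P)$ of arity zero. Then $D\sigma^0$ is a cocycle in $C(Y)$ of arity at most one. Put $\sigma=\sigma^0-g(1+K)^{-1}D\sigma^0$. This is a cocycle with $f\sigma=(1,0)$, and its components grow at most geometrically.
\QED

We may decrease $\rho_0$ at will. Fix $0<r<\rho_0$, and attach to a cochain the series
\[
|\varphi|(x)=\sum_k\|\varphi_k\|r^ke^{kx},
\]
regarded as a power series in $x$. Its value at $x\ge0$ is $\|\varphi\|_{re^x}$. Define $|\nu|$ in the same way. The symbol $\ll$ denotes coefficientwise inequality, and a prime denotes $d/dx$. The letter $c$ denotes a power series with nonnegative coefficients that converges for $0\le x<\log(\rho_0/r)$. It may change from line to line, but does not depend on $\varphi$, $\gamma$ or $\nu$. Counting terms gives
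\begin{equation}\label{basic}
|R_\gamma\varphi|\ll r^{-1}|\gamma|\,|\varphi|',\qquad |L_\nu\varphi|\ll|\nu|\,|\varphi| .
\end{equation}
For $M=A$ or $A^*$ we have $|\nu|\ll r^{-1}|\gamma|'$.

\begin{Definition}
An operator $h$ on $C(M)$ is {\it tame} if, for all $\varphi$ and all $\gamma\in C^2(A)$,
\[
|h\varphi|\ll c|\varphi|,\qquad |[h,R_\gamma]\varphi|\ll c|\gamma|\,|\varphi| .
\]
It is {\it smoothing} if $|h\varphi|\ll c\sum_{k\le N}\|\varphi_k\|$.
\end{Definition}

Sums and composites of tame operators are tame. Smoothing operators are tame by \eqref{basic}.

\begin{Proposition}\label{tame}
Let $M$ be a Banach dg bimodule. Write $\Hom(P,M)$ for the complex of bimodule maps.
\begin{enumerate}
\item If $M$ is finite, there is a tame $h$ with $[D,h]=1-\pi$, where $\pi$ is a smoothing idempotent of finite rank and $D\pi=\pi D=0$.
\item If $\Hom(P,M)$ has an operator $g$ with $[d,g]=1$ in degree zero, there is a tame $h$ with $[D,h]=1$ on $C^0(M)$.
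\end{enumerate}
\end{Proposition}

\Proof
Regard a cochain $\varphi$ as a bimodule map $\tilde\varphi:\Br\to M$. We have chain maps
\[
\alpha:C(M)\to\Hom(P,M),\quad \varphi\mapsto\tilde\varphi j,\qquad
\beta:\Hom(P,M)\to C(M),\quad \psi\mapsto\psi\sigma .
\]
For every bounded operator $g$, the composite $\beta g\alpha$ is smoothing.

Let $\Delta:\Br\to\Br\otimes_A\Br$ be the comultiplication. Let $\lambda:\Br\otimes_A\Br\to\Br$ join two words, making the middle factor a letter. Then $[d,\lambda]=\epsilon\otimes1-1\otimes\epsilon$ (cf.\ \cite{NW}). Since $\epsilon j\sigma=1$, the map $\lambda(j\tilde\sigma\otimes1)\Delta$ is a homotopy between $1$ and $j\tilde\sigma$. It induces an operator $h_0$ on $C(M)$ with $[D,h_0]=1-\beta\alpha$. Explicitly, write $j\sigma_i(a_1,\dots,a_i)=\sum y_0[y_1|\cdots|y_n]y$, where $n\le N$. Then
\[
(h_0\varphi)(a_1,\dots,a_k)=\sum_{i}\sum\pm\, y_0\,\varphi(y_1,\dots,y_n,y,a_{i+1},\dots,a_k).
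\]
Hence $|h_0\varphi|\ll C|\sigma|\,|\varphi|$ for a constant $C$.

Now consider $[h_0,R_\gamma]\varphi$. The terms in which the output of $\gamma$ lies to the right of $y$ occur twice, with opposite signs. In the remaining terms, the output of $\gamma$ is either one of the first $n+1$ arguments of $\varphi$, or an argument of $\sigma$. Therefore
\[
|[h_0,R_\gamma]\varphi|\ll C(|\sigma|+|\sigma|')\,|\gamma|\,|\varphi| ,
\]
and $h_0$ is tame. In case (2) we take $h=h_0+\beta g\alpha$.

In case (1) the complex $\Hom(P,M)$ is finite. Choose $g$ with $[d,g]=1-e_0$, where $e_0$ has finite rank and $de_0=e_0d=0$. Put $h_1=h_0+\beta g\alpha$ and $e=\beta e_0\alpha$. Then $[D,h_1]=1-e$ and $De=eD=0$. It follows that $e(1-e)e=0$, so $\pi=e^2$ is idempotent. We take $h=(1+e)h_1$.
\QED

For such an $h$ we have $[D_\gamma,h]=[D,h]+K_\gamma$, where $K_\gamma=[R_\gamma+L_\nu,h]$ satisfies
\begin{equation}\label{Kest}
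|K_\gamma\varphi|\ll c(|\gamma|+|\nu|)\,|\varphi| .
\end{equation}
In case (1), put $G_z=(z-1+\pi)^{-1}=z^{-1}\pi+(z-1)^{-1}(1-\pi)$ and
\begin{equation}\label{Riesz}
\Pi_\gamma=\frac1{2\pi i}\oint_{|z|=1/2}\ \sum_{n\ge0}G_z(K_\gamma G_z)^n\,dz .
\end{equation}
The integrand is the resolvent of $[D_\gamma,h]$.

\begin{Corollary}\label{perturb}
Let $r<\rho<\rho_+\le\rho_0$. Suppose that $\|\gamma\|_\rho+\|\nu\|_\rho$ is sufficiently small.
\begin{enumerate}
\item In case (1), assume that $\operatorname{im}\pi$ lies in even degrees. Then $(\CCC(M),D_\gamma)$ has a deformation retraction onto $\operatorname{im}\pi$ with zero differential. It depends holomorphically on $(\gamma,\nu)$.
\item In case (2), $\HH^0(A_\gamma,M)=0$.
\end{enumerate}
\end{Corollary}

\Proof
By \eqref{Kest}, the operator $K_\gamma$ is uniformly small for the norms $\|\cdot\|_{\rho'}$ with $r\le\rho'\le\rho$. Put $T=[D_\gamma,h]$. It commutes with $D_\gamma$.

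In case (1), the series \eqref{Riesz} converges to the Riesz projector of $T$. It commutes with $D_\gamma$ on $\CCC(M)$. It is close to $\pi$, so it maps $\operatorname{im}\pi$ isomorphically onto $\operatorname{im}\Pi_\gamma$. The differential vanishes there by parity. On $\ker\Pi_\gamma$ the operator $T$ is invertible, and $hT^{-1}(1-\Pi_\gamma)$ is the required homotopy.

In case (2), let $\varphi$ be a cocycle of degree zero. Then $\psi=\sum(1-T)^n\varphi$ is a cocycle, and $\varphi=T\psi=D_\gamma h\psi$.
\QED

\subsection{}
We next construct objects with no obstructions.

\begin{Construction}\label{choices}
Fix an ample $\OO(1)$. Choose a high power $L$ of it with $H^1(L)=H^2(L)=0$, and sections $w_0,\dots,w_3\in H^0(L)$ such that:
\begin{enumerate}
\item[(a)] $w_1,w_2,w_3$ have no common zero;
\item[(b)] the map $(w_0,\dots,w_3):H^2(L^{-1})\to H^2(\OO)^4$ is surjective.
\end{enumerate}
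Both conditions are Zariski open, and (a) holds generically. By Serre duality, (b) says that the map $H^0(\omega_X)^4\to H^0(\omega_X\otimes L)$ given by the $w_i$ is injective. This holds if the vanishing orders of the $w_i$ at some point are sufficiently far apart. So such sections exist. Let $Q$ be the complex $(w_1,w_2,w_3):L^{-1}\to\OO^3$. It resolves a vector bundle of rank two.

Put $Q_i=Q(-n_i)$ for $i=1,\dots,5$, and consider the functors
\[
\Phi_i^0=\operatorname{Cone}\bigl(Q_i\otimes\RHom(Q_i,-)\to\operatorname{id}\bigr),\qquad
\Phi_i^1=Q_i\otimes\RHom(Q_i,-)[1].
\]
Let $\KKK$ be a Fourier--Mukai kernel that is a coherent sheaf. Suppose that $n_i$ is large relative to $\KKK$. By relative Serre vanishing and global generation, composition with $\Phi_i^0$ or $\Phi_i^1$ turns $\KKK$ into a coherent sheaf shifted by $[1]$. Start from $\OO_\Delta$ and choose $n_1,\dots,n_5$ successively. Only finitely many sheaves occur at each step, so we can arrange that:
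\begin{enumerate}
\item[(c)] each of the $32$ composites $\Phi_5^{\bullet}\cdots\Phi_1^{\bullet}$ has kernel $\KKK[5]$ for a coherent sheaf $\KKK$;
\item[(d)] $\RHom(Q_2,Q_1)$ is nonzero and concentrated in degree zero.
\end{enumerate}
From now on the list defining $A$ contains all $\OO(-n_i)$ and $L^{-1}(-n_i)$.
\end{Construction}

Let $V=\ell^2$. Choose isometries $s_1,s_2,s_3$ of $V$ with $\sum s_ks_k^*=1$. For $\varepsilon\in\CC$, let $E_i^\varepsilon$ be the complex
\[
L^{-1}(-n_i)\otimes V\xrightarrow{\ \varepsilon w_0\otimes1+\sum_{k=1}^3w_k\otimes s_k\ }\OO(-n_i)\otimes V .
\]
Write $W_i$ for its multiplicity space. Let $\mathfrak E_i$ be the subalgebra of endomorphisms given by $2\times2$ matrices with entries in the spaces $A(a,b)\otimes\BB(V)$. The twisting map $\theta_i^\varepsilon$ lies in $\mathfrak E_i$. After rescaling the $w_k$, we may assume that $\|\theta_i^\varepsilon\|<\rho/2$ for $|\varepsilon|\le1$. The isomorphism $(s_1^*,s_2^*,s_3^*):V\to V^3$ identifies $E_i^0$ with $Q_i\otimes V$.

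\begin{Lemma}\label{cuntz}
If $\varepsilon\ne0$, the complex $(\mathfrak E_i,d)$ twisted by $\theta_i^\varepsilon$ has an operator $g$ with $[d,g]=1$ in degree two.
\end{Lemma}

\Proof
Contract $A$ onto its cohomology. By the perturbation lemma, $\mathfrak E_i$ is homotopy equivalent to a complex with terms
\[
H^q(L^{-1})\otimes\BB(V),\qquad H^q(\OO)\otimes\BB(V)^2,\qquad H^q(L)\otimes\BB(V)
\]
in degrees $q-1$, $q$ and $q+1$, respectively. It vanishes in degrees above two. Its term of degree two is $H^2(\OO)\otimes\BB(V)^2$. The differential from $H^2(L^{-1})\otimes\BB(V)$ to this term is given by left and right composition with $\theta_i^\varepsilon$. It suffices to show that this map has a bounded right inverse.

By (b), we have to solve the equations
\[
\varepsilon b_0+\sum_{k=1}^3s_kb_k=y,\qquad \varepsilon b_0+\sum_{k=1}^3b_ks_k=z
\]
in $\BB(V)$, boundedly and linearly in $(y,z)$. The map $\Psi(v)=\sum s_kvs_k^*$ has norm one, so $\Psi-3$ is invertible. Put $v=(\Psi-3)^{-1}(y-z)$, $b_k=vs_k^*$ for $k\ge1$, and $b_0=\varepsilon^{-1}(z-3v)$.
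\QED

\begin{Proposition}\label{lift}
Fix $\varepsilon\ne0$ with $|\varepsilon|\le1$. If $\|\gamma\|_{\rho_+}$ is sufficiently small, there are objects $E_i=(W_i,\theta_i)$ of $\Tw(A_\gamma)$ with $\theta_i\in\mathfrak E_i$ and $\|\theta_i-\theta_i^\varepsilon\|=O(\|\gamma\|_{\rho_+})$.
\end{Proposition}

\Proof
For $\theta=\theta_i^\varepsilon+\xi$, write
\[
\Omega=\sum_km_k(\theta,\dots,\theta)=d\xi+N(\xi).
\]
Then $N(0)=O(\|\gamma\|_{\rho_+})$. On a small ball of radius $\eta$, the map $N$ has Lipschitz constant $O(\eta+\|\gamma\|_{\rho_+})$. So the equation $\xi=-gN(\xi)$ has a solution of norm $O(\|\gamma\|_{\rho_+})$. For this solution,
\[
\Omega=N(\xi)-dgN(\xi)=gdN(\xi)=gd\Omega .
\]
The $A_\infty$-relations give the Bianchi identity $\sum m_k(\theta,\dots,\theta,\Omega,\theta,\dots,\theta)=0$. It has the form $(d+K)\Omega=0$ with $\|K\|=O(\|\gamma\|_{\rho_+})$. Hence $\Omega=-gK\Omega$, and $\Omega=0$.
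\QED

\subsection{}
We prove generation by comparing the diagonal bimodule with a bar construction, as is done for Fukaya categories \cite{Sei,Abo}. For $F\in\Tw(A_\gamma)$ and for objects $a,b$ of $A$, put
\[
\nuc(E_i,F)=W_i^*\otimes_\kk A\otimes_\kk V_F,\qquad \nuc(E_i,b)=W_i^*\otimes_\kk A(-,b),
\]
and $\hom(a,E_i)=A(a,-)\otimes_\kk W_i$. These spaces are preserved by the twisted operations, because $\theta_i\in\mathfrak E_i$. Define
\begin{multline*}
Z(a,b)=A(a,b)\ \oplus\\
\bigoplus_{i_1>\dots>i_k}\hom(a,E_{i_1})\otimes\nuc(E_{i_1},E_{i_2})\otimes\cdots\otimes\nuc(E_{i_k},b)\,[k],
\end{multline*}
where $I=\{i_1,\dots,i_k\}$ runs through the nonempty subsets of $\{1,\dots,5\}$.

Each operation on $Z$ applies one twisted $m$ to a block of consecutive factors, together with all the outer arguments. Since the $E_i$ have no curvature, this makes $Z$ an $A_\gamma$-bimodule. It is the cone of the evaluation map from the directed bar construction to the diagonal. In particular it contains $A_\gamma$ as a sub-bimodule.

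\begin{Proposition}\label{vanish}
If first $\varepsilon\neq0$ and then $\|\gamma\|_{\rho_+}$ are chosen sufficiently small, then $\HH^0(A_\gamma,Z)=0$.
\end{Proposition}

\Proof
Let $Z^0$ be the dg bimodule obtained for $\varepsilon=0$ and $\gamma=0$, when $E_i=Q_i\otimes V$. Let $Z^Q$ be the bimodule built in the same way from the $Q_i$. The summand of $Z^0$ indexed by $I$ is the corresponding summand of $Z^Q$, tensored with one copy of $V\otimes V^*$ for each $i\in I$. The part of the differential that removes $i$ applies the trace to the $i$-th copy.

Split $V\otimes V^*=\CC\oplus Y$, where $Y$ is the kernel of the trace. We obtain a decomposition of dg bimodules
\[
Z^0=\bigoplus_{J\subset\{1,\dots,5\}}Z_J\otimes Y^{\otimes J},
\]
where $Z_J$ is the quotient of $Z^Q$ formed by the summands with $I\supset J$. The bimodule $Z_J$ is finite. It represents the composite in (c) that uses $\Phi_i^1$ exactly for $i\in J$. Therefore $\Hom(P,Z_J)$ is finite, and
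\[
H^0\Hom(P,Z_J)=\Ext^5(\OO_\Delta,\KKK)\oplus\Ext^6(\OO_\Delta,\KKK)=0,
\]
since $X\times X$ is smooth of dimension four. Thus $Z^0$ satisfies the hypothesis of Proposition~\ref{tame}(2).

The bimodule $Z$ is a deformation of $Z^0$. Its correction $\nu$ consists of multiplications by $\theta_i-\theta_i^0$ and of terms involving $\gamma$. Each $\gamma_n$ contributes polynomially many terms in $n$. At most six of its arguments are factors of $Z$. The others are outer arguments or maps $\theta_i$, which have norm less than $\rho$. Since $\rho<\rho_+$, we get
\[
\|\nu\|_\rho\le C\Bigl(\max_i\|\theta_i-\theta_i^0\|+\|\gamma\|_{\rho_+}\Bigr).
\]
Now apply Corollary~\ref{perturb}(2).
\QED

\section{Main results}\label{Main}

\subsection{The curvature problem for surfaces}

\begin{Theorem}\label{surface}
Let $X$ be a smooth projective surface, and let $A$ be as in Construction~\ref{choices}. There is $\rho_0>0$ such that the following holds for all $0<\rho<\rho_+\le\rho_0$ and all deformations $\gamma$ with $\|\gamma\|_{\rho_+}$ sufficiently small.
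\begin{enumerate}
\item For all objects $F,F'$, the complex $\hom(F,F')$ is homotopy equivalent to a complex on $\BB_\kk(V_F,H^*(A)\otimes_\kk V_{F'})$. Here $H^*(A)$ is finite-dimensional.
\item The homotopy category of $\Tw(A_\gamma)$ is nonzero.
\item The objects $E_1,\dots,E_5$ generate $\Tw(A_\gamma)$.
\end{enumerate}
\end{Theorem}

\Proof
The differential of $\hom(F,F')$ differs from $\bar\partial\otimes1$ by an operator of norm at most $C\rho+O(\|\gamma\|_{\rho_+})$. The bound does not depend on $F$ or $F'$. For small $\rho_0$, the perturbation lemma gives (1).

By (d), $\hom(E_2^0,E_1^0)$ is homotopy equivalent to the nonzero space $\Hom(Q_2,Q_1)\otimes\BB(V)$, placed in degree zero. For small $\varepsilon$ and $\gamma$, the same is true of $\hom(E_2,E_1)$. This proves (2).

For (3), take an object $F$. Let $F^\sharp$ be the twisted complex with multiplicity space
\[
V_F\oplus\bigoplus_{i_1>\dots>i_k}W_{i_1}\otimes\nuc(E_{i_1},E_{i_2})\otimes\cdots\otimes\nuc(E_{i_k},F)\,[k].
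\]
Its twisting map has three parts:
\begin{itemize}
\item the diagonal part, given by $\theta_F$ and $\theta_{i_1}\otimes1$;
\item the pairing of $W_{i_1}$ with the factor $W_{i_1}^*$ that follows it;
\item the unit of $A$ times the bar differential on the factors $\nuc$.
\end{itemize}
This is the usual directed iterated twist of $F$. The last two parts either shorten the word, or raise the total degree of the factors $\nuc$. So they can be made small by rescaling, and $F^\sharp$ belongs to $\Tw(A_\gamma)$.

By construction $A\otimes_\kk V_{F^\sharp}=Z\otimes_\kk V_F$, and $\hom(F,F^\sharp)=Z(F,F)$ as complexes. The unit of $A_\gamma\subset Z$ is a cocycle in $\CCC^0(Z)$. Its image under \eqref{ev} is the inclusion $F\to F^\sharp$. By Proposition~\ref{vanish}, this inclusion is null-homotopic. Hence $F$ is a homotopy retract of $(F^\sharp/F)[-1]$. The filtration of $F^\sharp/F$ by $i_1$ has quotients of the form $E_i\otimes Y_i$.
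\QED

\subsection{The family of a K3 surface}
From now on $X$ is a K3 surface. The groups $\HH^n(A,A)$ have dimensions $1,22,1$ for $n=0,2,4$, and vanish otherwise. Integration against the holomorphic two-form is a trace $\tau\in C^{-2}(A^*)$ of arity zero. By Serre duality it induces a bimodule map $A\to A^*[-2]$ that is a homotopy equivalence of complexes.

\begin{Theorem}\label{family}
There are radii $\rho<\rho_+$, a ball $S\subset\HH^2(X)$ around $0$, and a holomorphic family $\gamma(s)$ of deformations of radius $\rho_+$, with $\gamma(0)=0$ and with Kodaira--Spencer map the identity. For every $s\in S$, the category $A_s=A_{\gamma(s)}$ has the following properties.
\begin{enumerate}
\item The conclusions of Theorem~\ref{surface} hold.
\item The groups $\HH^n(A_s,A)$ and $\HH^{n-2}(A_s,A^*)$ have dimensions $1,22,1$ for $n=0,2,4$, and vanish otherwise.
\item There is a cocycle $\tau_s\in\CCC^{-2}(A^*)$ that induces a homotopy equivalence $\hom(F,F')\to A^*(F,F')[-2]$ for all $F,F'\in\Tw(A_s)$.
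\end{enumerate}
\end{Theorem}

For objects of finite rank, $A^*(F,F')$ is the dual of $\hom(F',F)$. So (3) is Serre duality.

\medskip
\Proof
Apply Proposition~\ref{tame}(1) to $M=A$, and identify $\HH^2(X)$ with $\pi C^2(A)$. For $\kappa$ in this space, define a formal series $\gamma=\sum_{n\ge1}t^n\gamma^{(n)}(\kappa)$ by
\begin{equation}\label{ode}
\partial_t\gamma=\Pi_\gamma\kappa .
\end{equation}
Here $\Pi_\gamma$ is the series \eqref{Riesz}, expanded in $t$. The equation determines $\gamma$ recursively. The coefficient $\gamma^{(n)}$ is a homogeneous polynomial of degree $n$ in $\kappa$, and $\gamma^{(1)}=\kappa$.

Put $\Omega=D\gamma+\gamma\circ\gamma$. Then $\partial_t\Omega=D_\gamma\partial_t\gamma$ and $D_\gamma^2=[\Omega,-]$. Suppose that $\Omega\equiv0$ modulo $t^n$. Then $D_\gamma$ commutes with $[D_\gamma,h]$, and hence with $\Pi_\gamma$, modulo $t^n$. Since $\HH^3(X)=0$, we have $\pi=0$ on $C^3(A)$. There the integrand of \eqref{Riesz} is holomorphic inside the contour, so $\Pi_\gamma=0$ on $C^3(A)$. Thus
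\[
\partial_t\Omega\equiv\Pi_\gamma D_\gamma\kappa=0\pmod{t^n}.
\]
By induction, $\Omega=0$.

For $\|\kappa\|\le1$, the formulas \eqref{Kest}, \eqref{Riesz} and \eqref{ode} show by induction on $n$ that $\sum t^n|\gamma^{(n)}(\kappa)|\ll U(t,x)$, where
\[
\partial_tU=\frac{c}{1-c\,(U+\partial_xU)},\qquad U(0,x)=0 .
\]
By the Cauchy--Kovalevskaya theorem, $U$ converges at some point $(t_0,x_0)$ with $t_0>0$ and $0<x_0<\log(\rho_0/r)$. Put $\rho_+=re^{x_0}$, and choose $\rho$ with $r<\rho<\rho_+$. Then $\gamma(s)=\sum\gamma^{(n)}(s)$ converges in the norm $\|\cdot\|_{\rho_+}$ for $\|s\|<t_0$. After shrinking this ball, (1) follows from Theorem~\ref{surface}, and (2) from Corollary~\ref{perturb}(1).

For (3), use the operators for $M=A^*$ and put $\tau_s=\Pi_{\gamma(s)}\tau+D_{\gamma(s)}h\tau$. This is a cocycle, and $\|\tau_s-\tau\|_\rho=O(\|s\|)$. Letting $\hom(F,F')$ act on the cocycle $(\tau_s)_{F'}$ gives a chain map to $A^*(F,F')[-2]$. Compare its cone with the contractible complex
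\[
\BB_\kk\bigl(V_F,\operatorname{Cone}(A\to A^*[-2])\otimes_\kk V_{F'}\bigr).
\]
The two differentials differ by an operator of norm at most $C\rho+O(\|s\|)$, uniformly in $F$ and $F'$. So the cone is contractible, provided that $\rho_0$ and $S$ were chosen small.
\QED

\begin{Remark}
The Taylor series of $\gamma(s)$ is a miniversal Maurer--Cartan element of the Hochschild dg Lie algebra. By \cite{Iw}, this Lie algebra governs the deformations of $\operatorname{QCoh}(X)$ with its standard $t$-structure. In this sense $(A_s)$ continues those deformations to numerical values of the parameters.
\end{Remark}

\subsection{The period map}
Elements of $C(A^*)$ are functionals on the normalized Hochschild chains, and $D_\gamma$ is the transpose of the Hochschild boundary $b$. Let $B$ be Connes' operator, and let $u$ be a variable of degree two. For a cochain $\varphi$, let $\mathcal L_\varphi$ be the Lie derivative on chains, and let $\iota_\varphi$ be Getzler's contraction. The operator $\iota_\varphi$ is a polynomial of degree one in $u$, whose constant term is the cap product. Getzler's Cartan formula \cite{Get} (with the signs of \cite[Section 2]{AT}) is
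\begin{equation}\label{cartan}
[b+uB,\iota_\varphi]=-u\mathcal L_\varphi-\iota_{[m,\varphi]} .
\end{equation}
This identity uses only $m\circ m=0$ and the strict units, so $m_0$ need not vanish. It shows that the Gauss--Manin connection $\nabla_v=\partial_v\pm u^{-1}\iota_{\partial_vm}$ commutes with $b+uB$.

In any given arity, the transposes of $B$ and $\iota_{\partial_vm}$ have polynomially many terms. Each term involves at most one component of $m$ and one of $\partial_vm$. So these operators are continuous on $\CCC(A^*)$ and holomorphic in $s$. Define
\[
\HP^0(A_s)=H^0\bigl(\CCC(A^*)((u)),\ D_{\gamma(s)}+uB\bigr),
\]
with the filtration $F^p$ induced by $u^p\CCC(A^*)[[u]]$.

Perturb the retraction of Corollary~\ref{perturb}(1) by $uB$. The transferred differential vanishes by parity. Hence the spaces $\HP^0(A_s)$ form a holomorphic bundle of rank $24$ on $S$. It has a holomorphic connection $\nabla$ and subbundles $F^1\subset F^0$ of ranks $1$ and $23$.

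We use the following standard facts about the central fibre (see \cite{Wei,Kel,Bla} and \cite[Section 5]{Per}). We have $\HP_0(A)\simeq H^*(X,\CC)$, with $F^1=H^{2,0}$. The Chern character embeds $\Lambda_X=K^0_{\mathrm{top}}(X)$ as a lattice in this space. The Mukai pairing, which is induced by the Hom functor, restricts to the Euler form $\chi$ on $\Lambda_X$. Finally, $(\Lambda_X,-\chi)\simeq\Lambda$.

The pairing identifies $\HP^0(A)$ with $\Lambda_X\otimes\CC$. The {\it period} of $A_s$ is the line in $\Lambda_X\otimes\CC$ obtained by transporting $F^1\HP^0(A_s)$ along the segment from $s$ to $0$. It depends holomorphically on $s$.

We must show that it is isotropic. For uncurved categories, horizontality of the Mukai pairing is well known \cite{Shk,She}. We include a proof in the form that we need, based on Goodwillie's argument \cite{Goo}. In the next lemma tensor products are algebraic, and periodic complexes are completed $t$-adically.

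\begin{Lemma}\label{horizontal}
Let $\DDD$ be an uncurved, strictly unital $A_\infty$-deformation over $\CC[[t]]$ of a dg category $\DDD_0$ that is Morita equivalent to $A$. Identify $\HP_0(\DDD/\CC[[t]])$ with $\HP_0(\DDD_0)[[t]]$ by means of $\nabla$. Then $F^1$ and $F^0$ are orthogonal for the Mukai pairing of $\DDD_0$.
\end{Lemma}

\Proof
By parity, the relative negative cyclic homology is free over $\CC[[t]]$ in each degree. Consider the periodic complex of $\DDD$ over $\CC$, completed for the filtration by total order in $t$. Its graded pieces are the weight components of the periodic complex of $\DDD_0[t]$. Those of positive weight are acyclic, by \eqref{cartan} for the derivation $\vartheta=t\partial_t$. So this complex computes $\HP(\DDD_0)$. Projecting to the relative complex gives a section
\[
\mu:\HP(\DDD_0)\to\HP(\DDD/\CC[[t]])
\]
of the reduction modulo $t$. It is natural for $A_\infty$-functors.

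Now regard $\vartheta$ as a $\CC$-linear cochain of $\DDD$, so that $[m,\vartheta]=\pm t\partial_tm$. By \eqref{cartan}, the operator $\mathcal L_\vartheta+u^{-1}\iota_{[m,\vartheta]}$ is null-homotopic on the complex over $\CC$. It covers $t\nabla_{\partial_t}$. Hence the image of $\mu$ consists of the horizontal sections.

By the Yoneda embedding we may replace $\DDD$ with a dg category. The Mukai pairing over $\CC[[t]]$ is then the composite of three maps: reversal of chains, the cyclic shuffle product, and the map induced by the Hom functor to perfect $\CC[[t]]$-complexes. Each is defined compatibly over $\CC$ and over $\CC[[t]]$, so each commutes with $\mu$. For perfect $\CC[[t]]$-complexes, the image of $\mu$ is $\CC((u))$. Thus the pairing of horizontal sections is constant.

The three maps also respect the $u$-adic filtrations. So the pairing of $F^1$ with $F^0$ lies in the degree zero part of $u\CC[[t]][[u]]$, which vanishes.
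\QED

\begin{Theorem}\label{local}
Fix an isometry $\Lambda_X\simeq\Lambda$. After shrinking $S$, the period map is an isomorphism of $S$ onto an open neighbourhood of $H^{2,0}(X)$ in $\QQQ$.
\end{Theorem}

\Proof
Fix $\kappa\in\HH^2(X)$, and let $A_t$ be the Taylor expansion of $A_{t\kappa}$ over $\CC[[t]]$. Restrict convergent cochains to algebraic chains. This commutes with $b$, $B$ and $\nabla$, and is a quasi-isomorphism modulo $(t,u)$. Hence the formal completion of the bundle $\HP^0(A_{t\kappa})$ is dual to $\HP_0(A_t/\CC[[t]])$. Under this duality its line $F^1$ is the annihilator of $F^0$.

We remove the curvature of $A_t$ by the cone construction of Lowen--Van den Bergh \cite{LV}. Write the curvature at an object $a$ as $tq_a$. Twist $a\oplus a[-1]$ by the map whose off-diagonal entries are $q_a$ and $\pm t\cdot1$. The $A_\infty$-relations give $m_1(q_a)=0$. The operation $m_2$ cancels the curvature. Higher operations vanish on this twisting map, because each of their terms contains a unit. So we obtain an object $a'$ without curvature.

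Modulo $t$, the object $a'$ is the cone of a class in $H^2(\OO_X)$. This class has square zero, so $a'$ and $a$ generate the same thick subcategory. Let $\DDD$ be the uncurved category of the objects $a'$. Both $A_t$ and $\DDD$ are full subcategories of the curved category on all $a$ and $a'$. The two inclusions commute strictly with $b$, $B$ and $\nabla$. They are Morita equivalences modulo $t$. Hence they identify the periodic homologies, with their filtrations and connections.

By Lemma~\ref{horizontal} and a comparison of ranks, $(F^0)^\perp=F^1\subset F^0$ in $\HP_0(A_t/\CC[[t]])$. Therefore the period of $A_{t\kappa}$ is isotropic to all orders in $t$. Since it is holomorphic, it is isotropic. The inequality defining $\QQQ$ holds at $s=0$, and so it holds nearby.

The derivative of the period map at $0$ is the leading term of $\nabla$. Up to sign, it sends $\kappa$ to $\kappa\cup\tau\in F^0/F^1=\HH^0(A,A^*)$. This map is bijective, because $\tau$ induces a quasi-isomorphism of bimodules $A\to A^*[-2]$. So the period map is an immersion at $0$ between manifolds of dimension $22$.
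\QED

\subsection{Surjectivity}
We identify $\QQQ$ with the space of oriented positive two-planes in $\Lambda_\RR$. The following lemma is a case of Verbitsky's description of orbit closures \cite{Ver}. We recall the argument.

\begin{Lemma}\label{ratner}
The closure of every $\operatorname{O}(\Lambda)$-orbit in $\QQQ$ contains a rational plane. If a plane contains no nonzero rational vector, its orbit is dense.
\end{Lemma}

\Proof
Put $G=\SO(\Lambda_\RR)^\circ$ and $\Gamma=G\cap\operatorname{O}(\Lambda)$. For $\Sigma\in\QQQ$, the group $H=\SO(\Sigma^\perp)^\circ\simeq\SO(2,20)^\circ$ is generated by unipotent one-parameter subgroups. Ratner's theorem \cite{Rat} gives a closed connected subgroup $H'\supset H$ such that $\overline{\Gamma H}=\Gamma H'$ and $\Gamma\cap H'$ is a lattice in $H'$. Thus $\overline{\Gamma\Sigma}\supset H'\Sigma$.

As an $H$-module, the Lie algebra of $G$ is $\mathfrak{so}(\Sigma^\perp)\oplus(\Sigma\otimes\Sigma^\perp)\oplus\mathfrak{so}(\Sigma)$. This leaves three cases.
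\begin{enumerate}
\item $H'=G$. Then the orbit is dense.
\item $H'=\SO(v^\perp)^\circ$ for a nonzero $v\in\Sigma$. By Borel density, $\RR v$ is the fixed space of $\Gamma\cap H'$, so it is rational. The set $H'\Sigma$ is open among the planes containing $v$. Hence it contains a rational plane.
\item $H'=H$ or $H'=\SO(\Sigma)\times H$. By Borel density, $\Sigma$ is the fixed space of the commutator subgroup of $\Gamma\cap H'$. So $\Sigma$ is rational.
\end{enumerate}
In the last two cases $\Sigma$ contains a nonzero rational vector.
\QED

\begin{Theorem}\label{surj}
For every $\Sigma\in\QQQ$ there are a projective K3 surface $X$, a member $A_s$ of the family of Theorem~\ref{family}, and an isometry $\Lambda_X\simeq\Lambda$ that carries the period of $A_s$ to $\Sigma$. One can take $X$ of Picard number $20$. If $\Sigma$ contains no nonzero rational vector, one can take any projective K3 surface $X$, with $s$ arbitrarily small.
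\end{Theorem}

\Proof
By Lemma~\ref{ratner}, the orbit closure of $\Sigma$ contains a rational plane $\Sigma_0$. The lattice $T=\Sigma_0\cap\Lambda$ is even, oriented and positive definite of rank two. By Shioda--Inose \cite{SI}, it is the oriented transcendental lattice of a projective K3 surface $X$ of Picard number $20$. A primitive embedding of $T$ into $\Lambda$ is unique up to isometry \cite{Nik}. So there is an isometry $\Lambda_X\simeq\Lambda$ under which $X$ has period $\Sigma_0$.

By Theorem~\ref{local}, the periods of the $A_s$ fill a neighbourhood of $\Sigma_0$. This neighbourhood contains $g\Sigma$ for some $g\in\operatorname{O}(\Lambda)$. Composing the isometry with $g^{-1}$ proves the first two assertions. If the orbit of $\Sigma$ is dense, it meets every neighbourhood of the period of any marked $X$. This proves the last assertion.
\QED

\end{document}
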